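\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[textwidth=440pt,textheight=650pt]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\M}{\mathbf{m}_\infty}
\newcommand{\ex}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimA}{\dim_{\mathrm{A}}}
\newcommand{\dimN}{\dim_{\mathrm{N}}}
\newcommand{\dimqA}{\dim_{\mathrm{qA}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\mult}{mult}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title[Optimal Euclidean embeddings]{On the optimal dimension in Assouad's theorem and embeddings of the Brownian map}
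\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Assouad's theorem embeds every snowflake $(X,d^\alpha)$, $0<\alpha<1$, of a doubling metric space into some $\R^n$ by a bi-Lipschitz map. We determine the optimal $n$. If $n$ exceeds twice the Nagata dimension of $X$, an embedding exists if and only if the Assouad dimension of $X$ is less than $\alpha n$. For $\alpha\le 1/2$ this criterion holds for every metric space. The least $n$ that accommodates all spaces of Assouad dimension at most $s$ is $\max\{\lfloor s/\alpha\rfloor,2\lfloor s\rfloor\}+1$.

The construction also applies to random spaces that are not doubling. The $\alpha$-snowflake of the Brownian map embeds into $\R^n$ with subpolynomial error exactly when $\alpha n\ge4$, and the error is polylogarithmic when $\alpha n>4$. The Brownian map itself embeds into $\R^5$ with subpolynomial error. We obtain corresponding results for the continuum random tree and for Liouville quantum gravity.
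\end{abstract}

\maketitle

\section{Introduction}

The Brownian map is the scaling limit of large random quadrangulations of the sphere \cite{LG13,Mie}. It is a compact geodesic space of Hausdorff dimension $4$ that is homeomorphic to $\mathbb{S}^2$. It is built from Aldous' Brownian continuum random tree (CRT) \cite{Ald}, which has dimension $2$. Both come as abstract metric spaces. One would like to know how faithfully they can be drawn in a Euclidean space, and how many dimensions such a drawing needs.

The answers so far have been mostly negative. Troscheit \cite{Tro} showed that neither space has a quasisymmetric embedding into any $\R^n$, even after the metric $d$ is replaced by a \emph{snowflake} $d^\alpha$. Hughes \cite{Hug} extended this to Liouville quantum gravity. Miller and Tian have since computed the conformal dimensions of both spaces \cite{MT1,MT2} and proved that the Brownian map is quasisymmetrically rigid \cite{MT3}. Miller, Ransford and Yip \cite{MRY} showed that a random triangulation with $N$ vertices needs distortion $(\log N)^{1/4-o(1)}$ even in Hilbert space. In the positive direction, Chrontsios-Garitsis and Troscheit \cite{CT} gave a non-injective substitute for an embedding of such spaces. There are also general embedding theorems with H\"older or logarithmic losses, due to Hunt and Kaloshin \cite{HK} and to Olson and Robinson \cite{OR}. None of these results identifies the number of dimensions required.

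To our knowledge this number was unknown even for doubling spaces. Assouad \cite{Ass} proved that for every doubling space $(X,d)$ and every $\alpha\in(0,1)$, the snowflake $(X,d^\alpha)$ has a bi-Lipschitz embedding into some $\R^n$. The value $\alpha=1$ must be excluded, even for subsets of Hilbert space \cite{OAI}. Naor and Neiman \cite{NN} showed that for $\alpha>1/2$ one can take $n$ to be a universal multiple of the logarithm of the doubling constant; see also \cite{GKL,ABN,DS}. Sharp conditions were available in special cases, such as the interval \cite{Ass} and ultrametric spaces \cite{LM}.

Two obstructions are evident. The first is volume: the Assouad dimension $\dimA X/\alpha$ of the snowflake has to be smaller than $n$. The second is topology: a $k$-dimensional space may need $2k+1$ dimensions. Our main result is that there are no others. If $n\ge2\dimN X+1$, where $\dimN$ is the Nagata dimension, then
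\[
(X,d^\alpha)\text{ has a bi-Lipschitz embedding into }\R^n\quad\Longleftrightarrow\quad\dimA X<\alpha n .
\]
For $\alpha\le1/2$ the condition on the Nagata dimension can be omitted.

The distortion of our embedding is polynomial in the covering constants of $X$, and these constants may be allowed to grow as the scale decreases. This brings the random spaces above within reach. For $\alpha\in(0,1)$, the Brownian map $(\M,D)$ almost surely has an embedding $f$ into $\R^n$ with
\[
|f(x)-f(y)|=D(x,y)^{\alpha+o(1)}\qquad\text{uniformly as }D(x,y)\to0
\]
if and only if $\alpha n\ge4$. For $\alpha=1$ such an embedding exists in $\R^5$ and not in $\R^3$. We do not settle the one remaining case, $\alpha=1$ and $n=4$.

The proof alternates between two operations. The first spreads $X$ out by adding random Lipschitz bumps, one scale after another. As $\dimA X<\alpha n$, each scale reduces the number of pieces of $X$ lying over a given Euclidean ball, until this number is bounded. The second replaces the map by a piecewise linear map on the nerve of a cover and puts it in general position, which separates the remaining pieces. The second operation wastes a fixed amount of room and the first wins it back, so the losses do not accumulate. General position on nerves is the mechanism of the Menger--N\"obeling theorem \cite{HW}. A random map followed by a local perturbation was used, at a single scale, by Gromov and Guth \cite{GG} to find thick embeddings of simplicial complexes. The use of the Lov\'asz local lemma follows \cite{KL,GKL,ABN,NN}.

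Section~\ref{sec:general} contains the deterministic results, Theorems~\ref{thm:main} and~\ref{thm:quasi}. We apply them to the CRT in Section~\ref{sec:crt}, and to the Brownian map and Liouville quantum gravity in Section~\ref{sec:map}. Section~\ref{sec:discussion} discusses the borderline cases. In each section the statements come first and the proofs last.

\section{Assouad dimension and optimal embeddings}\label{sec:general}

\subsection{Three dimensions}
Let $(X,d)$ be a metric space. Balls $B(x,r)$ are closed, and $N(E,r)$ is the least number of sets of diameter at most $r$ that cover $E$. Given $A\ge1$, $s\ge0$ and an integer $k\ge0$, consider two conditions at a scale $r>0$.
\begin{itemize}
\item[$(\mathrm C_r)$] $N(E,r)\le A(R/r)^s$ whenever $R\ge r$ and $E\subseteq X$ has diameter at most $R$.
\item[$(\mathrm N_r)$] $X$ has a cover by sets of diameter at most $Ar$ such that every set of diameter at most $r$ meets at most $k+1$ of them.
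\end{itemize}
Both conditions pass to subsets. The \textbf{Assouad dimension} $\dimA X$ is the infimum of those $s$ for which $(\mathrm C_r)$ holds for all $r>0$ with a single constant $A$. It is finite exactly when $X$ is doubling. The \textbf{Nagata dimension} $\dimN X$ is the least $k$ for which $(\mathrm N_r)$ holds for all $r>0$ with a single $A$.

For compact $X$, the \textbf{quasi-Assouad dimension} $\dimqA X$ is the least $s$ for which $(\mathrm C_r)$ holds with $A=r^{-o(1)}$ as $r\to0$. The least value exists, because a factor $(R/r)^\eps$ can be traded for $Cr^{-\eps}$. This is an equivalent form of the definition of L\"u and Xi \cite{LX}.

A set $E\subseteq\R^n$ is \textbf{porous} if there is $c>0$ such that every ball of radius $R$ contains a point at distance at least $cR$ from $E$. We use three known facts.
\begin{itemize}
\item Every metric space satisfies $\dimN X\le\dimA X$ \cite{LR}.
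\item The Nagata dimension is invariant under quasisymmetric homeomorphisms \cite{LS}.
\item A set $E\subseteq\R^n$ is porous if and only if $\dimA E<n$ \cite{Luu}.
\end{itemize}

\subsection{Snowflakes of doubling spaces}

\begin{theorem}\label{thm:main}
Let $(X,d)$ be a metric space, let $0<\alpha<1$, and let $n\ge2\dimN X+1$. There are $L\ge1$ and $f\colon X\to\R^n$ with
\begin{equation}\label{eq:snow}
L^{-1}d(x,y)^\alpha\le|f(x)-f(y)|\le L\,d(x,y)^\alpha\qquad\text{for all }x,y\in X
\end{equation}
if and only if $\dimA X<\alpha n$. This condition is necessary for every $n\ge1$, whatever the Nagata dimension.
\end{theorem}

If $(\mathrm C_r)$ and $(\mathrm N_r)$ hold at all scales with $s<\alpha n$ and $2k+1\le n$, the proof gives $L\le(2A)^{C}$, where $C$ depends only on $n$, $s$ and $\alpha$. The optimal form of Assouad's theorem follows.

\begin{corollary}\label{cor:optimal}
Let $0<\alpha<1$ and $n\ge1$.
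\begin{enumerate}[\upshape(i)]
\item If $\alpha\le1/2$, a metric space $X$ has an embedding into $\R^n$ satisfying \eqref{eq:snow} if and only if $\dimA X<\alpha n$.
\item For $s\ge0$, the least $n$ such that every metric space with $\dimA X\le s$ has an embedding into $\R^n$ satisfying \eqref{eq:snow} is
\[
\max\{\lfloor s/\alpha\rfloor,\,2\lfloor s\rfloor\}+1 .
\]
\end{enumerate}
\end{corollary}

The \textbf{conformal Assouad dimension} of $X$ is the infimum of the Assouad dimensions of its quasisymmetric images. It cannot exceed $n$ if $X$ embeds quasisymmetrically into $\R^n$, and this is the obstruction used in \cite{Tro}. We obtain a converse.

\begin{corollary}\label{cor:qs}
Let $n\ge2\dimN X+1$. Then $X$ is quasisymmetric to a porous subset of $\R^n$ if and only if its conformal Assouad dimension is less than $n$.
\end{corollary}

\subsection{Spaces that need not be doubling}

\begin{definition}
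Let $X$ be compact and $\alpha>0$. A map $f\colon X\to\R^n$ is an \textbf{embedding of exponent $\alpha$} if for every $\eps>0$ there is $C$ such that
\[
C^{-1}d(x,y)^{\alpha+\eps}\le|f(x)-f(y)|\le C\,d(x,y)^{\alpha-\eps}\qquad\text{for all distinct }x,y\in X.
\]
Put $\ell(r)=\log(2+1/r)$. We call $f$ a \textbf{logarithmic embedding of exponent $\alpha$} if there are $C$ and $b$ such that
\[
C^{-1}\ell(d(x,y))^{-b}\le\frac{|f(x)-f(y)|}{d(x,y)^\alpha}\le C\,\ell(d(x,y))^{b}\qquad\text{for all distinct }x,y\in X.
\]
\end{definition}

Embeddings of exponent $1$ are the quasi-Lipschitz maps of Xi \cite{Xi}. They preserve the Hausdorff, packing and box dimensions of every subset. A space that contains a non-trivial geodesic has no embedding of exponent $\alpha>1$, since such a map would be constant along the geodesic.

\begin{theorem}\label{thm:quasi}
Let $X$ be a compact metric space. If $X$ has an embedding of exponent $\alpha$ into $\R^n$, then $\dimqA X\le\alpha n$. Conversely, suppose that $n\ge2\dimN X+1$.
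\begin{enumerate}[\upshape(i)]
\item If $0<\alpha<1$ and $\dimqA X\le\alpha n$, then $X$ has an embedding of exponent $\alpha$ into $\R^n$.
\item If $\dimqA X<n$, then $X$ has an embedding of exponent $1$ into $\R^n$.
\item If $0<\alpha<1$ and, for some $s<\alpha n$, condition $(\mathrm C_r)$ holds for all $r\le1$ with $A$ bounded by a constant times a power of $\ell(r)$, then $X$ has a logarithmic embedding of exponent $\alpha$ into $\R^n$.
\end{enumerate}
In each case the embeddings in question are dense in $C(X,\R^n)$.
\end{theorem}

\subsection{Proofs for Section~\ref{sec:general}}
We use the Lov\'asz local lemma \cite{AS} in the following form. Consider finitely many events, each determined by a subset of a family of independent random variables. Suppose that each event has probability at most $p$ and shares a variable with at most $q$ others. If $ep(q+1)\le1$, then with positive probability none of the events occurs.

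Until the end of Proposition~\ref{prop:refine} we fix a compact space $X$ and parameters
\[
n\ge2k+1,\qquad0<\alpha<1,\qquad0\le s<\alpha n,\qquad\delta=\frac{\alpha n-s}{2},\qquad a=3n^2+3n .
\]
Constants denoted by $C$ depend only on $n$. We also fix $A\ge1$ and a number
\begin{equation}\label{eq:Lambda}
\Lambda\ge(2A)^{C_0},
\end{equation}
where $C_0=C_0(n,s,\alpha)\ge1$ is large. In particular $A\le\Lambda$, and each of $\Lambda^{\alpha}$, $\Lambda^{1-\alpha}$ and $\Lambda^\delta/A$ exceeds any prescribed constant depending on $n$. We say that $X$ is \emph{controlled above $r$} if $(\mathrm C_t)$ and $(\mathrm N_t)$ hold with these $A,s,k$ for all $t\ge r$.

Suppose that $(\mathrm N_r)$ holds, and let $(U_v)$ be the non-empty members of the cover. There are finitely many, by compactness. Put
\[
\varphi_v(x)=\max\{0,\,1-2d(x,U_v)/r\},\qquad\lambda_v=\varphi_v\Big/\sum_w\varphi_w,\qquad V_v=\{\lambda_v>0\}.
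\]
At each point, at most $k+1$ of the $\varphi_v$ are non-zero and their sum is at least $1$. Hence
\begin{equation}\label{eq:pou}
\diam V_v\le2Ar,\qquad\max_v\lambda_v(x)\ge\frac1{k+1},\qquad\sum_v|\lambda_v(x)-\lambda_v(y)|\le8(k+1)\frac{d(x,y)}r .
\end{equation}
In both lemmas below, $(\xi_v)$ are independent and uniformly distributed in the unit ball of $\R^n$.

The \emph{multiplicity} of $F\colon X\to\R^n$ at the scales $(r,\rho)$ is
\[
\mult(F;r,\rho)=\sup_{z\in\R^n}N\big(F^{-1}(B(z,\rho)),\,r\big).
\]
The first lemma lowers it by passing to a smaller scale.

\begin{lemma}[Spreading]\label{lem:spread}
Let $r,\rho>0$, put $r'=r/\Lambda$ and $\rho'=\rho/\Lambda^\alpha$, and let $X$ be controlled above $r'/3$. Suppose that $\Lip F\le\rho/r$ and $\mult(F;r,\rho)\le m$. Then there is $F'\colon X\to\R^n$ with
\[
\|F'-F\|_\infty\le\rho,\qquad\Lip F'\le\rho'/r',\qquad\mult(F';r',\rho')\le m':=\max\{\Lambda^{-\delta}m,\,\Lambda^{2n+2}\}.
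\]
\end{lemma}

\begin{proof}
Take the partition of unity at scale $r$ and put $F'=F+\rho\sum_v\lambda_v\xi_v$. For every outcome we have $\|F'-F\|_\infty\le\rho$, and by \eqref{eq:pou},
\[
\Lip F'\le(8k+9)\rho/r\le\Lambda^{1-\alpha}\rho/r=\rho'/r' .
\]

Let $Y\subseteq X$ be a maximal set with mutual distances greater than $r'/2$. By $(\mathrm C_{r'/3})$, a set of diameter at most $R$, where $R\ge r'$, contains at most $A(3R/r')^s$ points of $Y$. Let $\mathcal Z=(\rho'/\sqrt n)\,\mathbb Z^n$, and for $z\in\mathcal Z$ define
\[
W_z=\#\{y\in Y:|F'(y)-z|\le2\rho'\}.
\]
Any $z_0\in\R^n$ is within $\rho'/2$ of some $z\in\mathcal Z$. If $F'(x)\in B(z_0,\rho')$ and $y\in Y$ is within $r'/2$ of $x$, then $y$ is counted by $W_z$. So the balls of radius $r'/2$ about the points counted by $W_z$ cover $(F')^{-1}(B(z_0,\rho'))$. It therefore suffices to find an outcome with $W_z\le m'$ for all $z$.

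Only points of $Y_z=\{y\in Y:|F(y)-z|\le3\rho\}$ can contribute to $W_z$. The set $Y_z$ is covered by $Cm$ sets of diameter at most $r$, so $\#Y_z\le CAm\Lambda^s$. Given $y$, choose $v$ with $\lambda_v(y)\ge1/(k+1)$ and condition on all variables except $\xi_v$. This shows that $y$ contributes with probability at most $(2(k+1)\rho'/\rho)^n\le C\Lambda^{-\alpha n}$. Thus
\[
\E W_z\le CAm\Lambda^{-2\delta}\le m'/4 .
\]

Each $V_v$ contains at most $A(6A\Lambda)^s\le C\Lambda^{2n+1}$ points of $Y$, and each $y$ lies in at most $k+1$ of the $V_v$. Greedy colouring therefore splits $Y_z$ into $\Delta\le C\Lambda^{2n+1}$ classes such that no $V_v$ contains two points of the same class. The contribution $W_{z,i}$ of the $i$th class is a sum of independent indicators, so $\E e^{W_{z,i}}\le\exp((e-1)\E W_{z,i})$. H\"older's inequality gives $\E e^{W_z/\Delta}\le\exp((e-1)\E W_z/\Delta)$, whence
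\[
\Prob(W_z>m')\le e^{-m'/(2\Delta)}\le e^{-\Lambda/C}.
\]

Only finitely many $Y_z$ are non-empty, and $W_z$ is determined by those $\xi_v$ for which $V_v$ meets $Y_z$. If some $V_v$ meets both $Y_z$ and $Y_{z'}$, then $|z-z'|\le(2A+6)\rho$, because $\Lip F\le\rho/r$. For a given $z$ there are at most $C(A\Lambda)^n\le C\Lambda^{2n}$ such $z'\in\mathcal Z$. As $\Lambda$ is large, the local lemma applies.
\end{proof}

The second lemma turns a map of bounded multiplicity into an embedding at a given resolution, in the following sense.

\begin{definition}
A map $F\colon X\to\R^n$ is an \textbf{$(r,\rho,Q)$-sketch} if $\Lip F\le Q\rho/r$ and
\[
|F(x)-F(y)|\ge\rho/Q\qquad\text{whenever }d(x,y)\ge Qr .
\]
\end{definition}

A sketch remains a sketch when $Q$ is increased.

\begin{lemma}[Separating]\label{lem:separate}
Let $X$ be controlled above $r$. Suppose that $\Lip F\le\rho/r$ and $\mult(F;r,\rho)\le\Lambda^{2n+2}$. Then there is an $(r,\rho,\Lambda^a)$-sketch $G$ with $\|G-F\|_\infty\le3A\rho$.
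\end{lemma}

\begin{proof}
Take the partition of unity at scale $r$, choose points $x_v\in U_v$, and put
\[
p_v=F(x_v)+\rho\xi_v,\qquad G=\sum_v\lambda_vp_v .
\]
For $x\in V_v$ we have $|F(x_v)-F(x)|\le2A\rho$, so $\|G-F\|_\infty\le3A\rho$. If $d(x,y)\le r$, write
\[
G(x)-G(y)=\sum_v\big(\lambda_v(x)-\lambda_v(y)\big)\big(p_v-F(x)\big).
\]
In every non-zero term $|p_v-F(x)|\le4A\rho$, so \eqref{eq:pou} bounds the sum by $CA\rho\,d(x,y)/r$. If $d(x,y)>r$, the same bound follows by comparing $G$ with $F$. Hence $\Lip G\le\Lambda^a\rho/r$ for every outcome.

Put $\tau=\Lambda^{-a}$. Call $(\sigma,\sigma')$ a \emph{close pair} if $\sigma$ and $\sigma'$ are disjoint non-empty sets of at most $k+1$ indices each, and $\{F(x_v):v\in\sigma\cup\sigma'\}$ has diameter at most $11A\rho$. A close pair is \emph{bad} if the convex hulls of $\{p_v:v\in\sigma\}$ and $\{p_v:v\in\sigma'\}$ are at distance less than $\tau\rho$.

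If no pair is bad, then $G$ is the required sketch. Indeed, suppose that $d(x,y)\ge\Lambda^ar$ and $|G(x)-G(y)|<\tau\rho$. The sets $\sigma=\{v:x\in V_v\}$ and $\sigma'=\{v:y\in V_v\}$ are disjoint, because $d(x,y)>2Ar$. Since $|F(x)-F(y)|\le7A\rho$, they form a close pair, and this pair is bad.

Next we bound the probability that a close pair is bad. Its points $p_v$ have diameter at most $13A\rho$. In each of the two simplices of barycentric coordinates, choose an $\ell^1$-net of mesh $\tau/(26A)$ with at most $(CA/\tau)^k$ points. If the pair is bad, there are net points $(b_v)_{v\in\sigma}$ and $(b'_v)_{v\in\sigma'}$ with
\[
\Big|\sum_{v\in\sigma}b_vp_v-\sum_{v\in\sigma'}b'_vp_v\Big|\le2\tau\rho .
\]
Some $b_v$ is at least $1/(k+1)$, and this index $v$ does not belong to $\sigma'$. Conditioning on all variables except $\xi_v$ shows that the inequality has probability at most $C\tau^n$. As $n\ge2k+1$, the pair is bad with probability at most
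\[
CA^{2k}\tau^{n-2k}\le C\Lambda^{n-1-a}.
\]

Finally, fix an index $v$. The preimage of $B(F(x_v),11A\rho)$ under $F$ is covered by $CA^n\Lambda^{2n+2}$ sets of diameter at most $r$, and each of these contains $x_w$ for at most $k+1$ indices $w$. So at most $C\Lambda^{3n+2}$ indices occur in a close pair together with $v$. Every close pair thus shares an index with at most $C\Lambda^{(3n+2)(2k+1)}\le C\Lambda^{3n^2+2n}$ others. The product of this number and the probability above is at most $C/\Lambda$, and the local lemma applies.
\end{proof}

Together, the two lemmas refine a sketch without changing its third parameter.

\begin{proposition}\label{prop:refine}
There is an integer $\nu=\nu(n,s,\alpha)\ge1$ with the following property. Let $\Lambda$ satisfy \eqref{eq:Lambda}, put $Q=\Lambda^a$, and let $X$ be controlled above $r/(3\Lambda^\nu)$. For every $(r,\rho,Q)$-sketch $F$ there is an $(r\Lambda^{-\nu},\rho\Lambda^{-\alpha\nu},Q)$-sketch $G$ with
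\[
\|G-F\|_\infty\le\frac{\rho}{10Q}.
\]
\end{proposition}

\begin{proof}
Choose integers $I$ and $J$ with
\[
(1-\alpha)I\ge a,\qquad\alpha I\ge a+2,\qquad\delta J\ge1+n(a+I),
\]
and put $\nu=I+J$. Write $r_i=r\Lambda^{-i}$ and $\rho_i=\rho\Lambda^{-\alpha i}$.

The first inequality gives $\Lip F\le\rho_I/r_I$. The second gives $\rho_I\le\rho/(Q\Lambda^2)$. Since $F$ is a sketch, the preimage of a ball of radius $\rho_I$ has diameter at most $Qr$, and so
\[
\mult(F;r_I,\rho_I)\le A(Q\Lambda^I)^s\le\Lambda^{1+n(a+I)}.
\]
Apply Lemma~\ref{lem:spread} successively at the scales $(r_i,\rho_i)$ for $i=I,\dots,\nu-1$. By the third inequality, the resulting map has multiplicity at most $\Lambda^{2n+2}$ at the scales $(r_\nu,\rho_\nu)$. Its Lipschitz constant is at most $\rho_\nu/r_\nu$. Lemma~\ref{lem:separate} now gives an $(r_\nu,\rho_\nu,Q)$-sketch $G$, and
\[
\|G-F\|_\infty\le\sum_{i\ge I}\rho_i+3A\rho_\nu\le5\Lambda\rho_I\le\frac{\rho}{10Q}.\qedhere
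\]
\end{proof}

We now iterate the proposition, allowing the constant $A$ and the exponent to vary. Let $X$ be compact with $\diam X=1$, and let $s<n$ and $2k+1\le n$. Suppose that $A(r)\ge1$ is non-increasing, that $A(r)=r^{-o(1)}$ as $r\to0$, and that $(\mathrm C_t)$ and $(\mathrm N_t)$ hold with constant $A(r)$ for all $t\ge r$.

Start with $r_0=\rho_0=1$, a Lipschitz map $F_0\colon X\to\R^n$, and an integer $\Lambda_{-1}\ge\max\{2,\Lip F_0\}$. Then $F_0$ is a $(1,1,\Lambda_{-1}^a)$-sketch, because the condition on distant pairs is empty. At step $j\ge0$ we select an exponent $\beta\in(s/n,1)$, and take the constants $C_0$ and $\nu$ that belong to it. Let $\Lambda_j$ be the least integer $\Lambda\ge\Lambda_{j-1}$ such that
\begin{equation}\label{eq:admissible}
\Lambda\ge\big(2A(r_j/(3\Lambda^\nu))\big)^{C_0}.
\end{equation}
It exists because $A$ is subpolynomial. Put
\[
Q_j=\Lambda_j^a,\qquad r_{j+1}=r_j\Lambda_j^{-\nu},\qquad\rho_{j+1}=\rho_j\Lambda_j^{-\beta\nu}.
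\]
The map $F_j$ is an $(r_j,\rho_j,Q_j)$-sketch. Proposition~\ref{prop:refine}, with $\beta$ in place of $\alpha$, gives an $(r_{j+1},\rho_{j+1},Q_j)$-sketch $F_{j+1}$ within $\rho_j/(10Q_j)$ of $F_j$.

The $Q_j$ are non-decreasing and $\rho_{j+1}\le\rho_j/2$. Hence the $F_j$ converge uniformly to a map $f$ with $\|f-F_j\|_\infty\le\rho_j/(5Q_j)$. It follows that for every $j$,
\begin{equation}\label{eq:limit}
\begin{aligned}
d(x,y)\le r_j\quad&\Longrightarrow\quad|f(x)-f(y)|\le2Q_j\rho_j,\\
d(x,y)\ge Q_jr_j\quad&\Longrightarrow\quad|f(x)-f(y)|\ge\rho_j/(2Q_j).
\end{aligned}
\end{equation}
Given $x\ne y$, we use the first line for the last $j$ with $r_j\ge d(x,y)$, and the second line for the first $j$ with $Q_jr_j\le d(x,y)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\dimA X<\alpha n$. Choose $s\in(\dimA X,\alpha n)$, put $k=\dimN X$, and choose $A$ so that $(\mathrm C_r)$ and $(\mathrm N_r)$ hold for all $r$. Assume first that $X$ is finite and has at least two points. Rescaling the metric does not affect $A$, so we may take $\diam X=1$.

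Run the iteration with $F_0=0$, with $\beta=\alpha$ at every step, and with $\Lambda_{-1}=\Lambda=\lceil(2A)^{C_0}\rceil$. Then $\Lambda_j=\Lambda$ and $\rho_j=r_j^\alpha$ for all $j$. By \eqref{eq:limit},
\[
\tfrac12\Lambda^{-2a-\nu}d(x,y)^\alpha\le|f(x)-f(y)|\le2\Lambda^{a+\nu}d(x,y)^\alpha .
\]
For a general $X$, fix $x_0\in X$. Every finite subset containing $x_0$ has an embedding that satisfies these bounds and sends $x_0$ to $0$. Tychonoff's theorem then gives such an embedding of $X$.

Conversely, let $f$ satisfy \eqref{eq:snow}. We show that $f(X)$ is porous. Let $m\ge4$ be an integer, and suppose that every point of a ball of radius $R$ is within $R/m$ of $f(X)$. Following a radius of the ball, we find $x_0,\dots,x_m\in X$ with $|f(x_i)-f(x_{i+1})|\le3R/m$ and $|f(x_0)-f(x_m)|\ge R/2$. The triangle inequality in $X$ gives
\[
(R/(2L))^{1/\alpha}\le d(x_0,x_m)\le m\,(3LR/m)^{1/\alpha}.
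\]
Since $\alpha<1$, this fails once $m$ is large in terms of $L$ and $\alpha$. So $f(X)$ is porous, and $\dimA X/\alpha=\dimA f(X)<n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:optimal}]
If $\alpha\le1/2$ and $\dimA X<\alpha n$, then $2\dimN X\le2\dimA X<n$, and Theorem~\ref{thm:main} applies. This proves (i).

The number $n$ in (ii) satisfies $\alpha n>s$ and $n\ge2\lfloor s\rfloor+1\ge2\dimN X+1$, so it suffices. No smaller number does. This is trivial for $s=0$. For $s>0$ there is a Cantor set of Assouad dimension $s$, which forces $n>s/\alpha$. With $k=\lfloor s\rfloor$, the $k$-skeleton of the $(2k+2)$-simplex has Assouad dimension $k$, and by the van Kampen--Flores theorem \cite{Mat} it has no topological embedding into $\R^{2k}$.
\end{proof}

The last example also shows that for $\alpha>1/2$ the hypothesis $n\ge2\dimN X+1$ cannot be removed from Theorem~\ref{thm:main}.

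\begin{proof}[Proof of Corollary~\ref{cor:qs}]
A porous subset of $\R^n$ has Assouad dimension less than $n$, which gives one implication. For the other, let $X'$ be quasisymmetric to $X$ with $\dimA X'<n$. Then $\dimN X'=\dimN X$. Choose $\alpha<1$ with $\dimA X'<\alpha n$. Theorem~\ref{thm:main} embeds $X'$ by a map satisfying \eqref{eq:snow}. Such a map is quasisymmetric, and we saw above that its image is porous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quasi}]
Let $f$ be an embedding of exponent $\alpha$, and let $\diam E\le R$ and $r\le\min\{R,1\}$. An $(r/2)$-separated subset of $E$ is mapped to a $cr^{\alpha+\eps}$-separated subset of a ball of radius $C'R^{\alpha-\eps}$. Hence $N(E,r)\le C''r^{-2\eps n}(R/r)^{\alpha n}$, and $\dimqA X\le\alpha n$.

For the converse we may assume $\diam X=1$. Put $k=\dimN X$. Let $s=\dimqA X$ in (i) and (ii), and let $s$ be as given in (iii). We run the iteration above. Lipschitz maps are dense in $C(X,\R^n)$, and $\|f-F_0\|_\infty\le\Lambda_{-1}^{-a}$ with $\Lambda_{-1}$ as large as we like, so the density statement will be automatic.

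We first bound $\Lambda_j$. Put $L(r)=\lceil(2A(r^2))^{C_0}\rceil$, so that $L(r)=r^{-o(1)}$. If $\Lambda=\max\{\Lambda_{j-1},L(r_j)\}$ satisfies $3\Lambda^\nu\le1/r_j$, then it satisfies \eqref{eq:admissible}, and so
\begin{equation}\label{eq:growth}
\Lambda_j\le\max\{\Lambda_{j-1},L(r_j)\}.
\end{equation}
Suppose that $\beta$ is kept fixed from some step on. Then \eqref{eq:growth} applies for all large $j$, because $r_j\Lambda_{j-1}^\nu=r_{j-1}\to0$. In that case $\Lambda_j=O(L(r_j))=r_j^{-o(1)}$.

For (iii), take $\beta=\alpha$ throughout. Then $\rho_j=r_j^\alpha$, while $Q_j$ and $r_j/r_{j+1}$ are bounded by a constant times a power of $\ell(r_j)$. Thus \eqref{eq:limit} shows that $f$ is a logarithmic embedding of exponent $\alpha$.

In (i), and in (ii) with $\alpha=1$, we can choose $\beta_i\in(s/n,1)$ with $\beta_i\to\alpha$. Let $\nu_i$ and $L_i$ belong to $\beta_i$. We begin with $\beta_1$, and pass from $\beta_{i-1}$ to $\beta_i$ at a step $j$ so late that
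\[
3\Lambda_{j-1}^{\nu_i+a}\le r_j^{-1/i}\qquad\text{and}\qquad3L_i(r)^{\nu_i+a}\le r^{-1/i}\quad\text{for all }r\le r_j .
\]
Such a step exists by the bound for fixed $\beta$. By \eqref{eq:growth} and induction, $3\Lambda_j^{\nu_i+a}\le r_j^{-1/i}$ for as long as $\beta_i$ is in use. Consequently
\[
\frac{\log r_{j+1}}{\log r_j}\to1,\qquad\frac{\log Q_j}{\log r_j}\to0,\qquad\frac{\log\rho_j}{\log r_j}\to\alpha .
\]
The last limit holds because $\log\rho_j/\log r_j$ is a weighted average of the exponents used before step $j$, with total weight tending to infinity. By \eqref{eq:limit}, $f$ is an embedding of exponent $\alpha$.
\end{proof}

\section{The Brownian continuum random tree}\label{sec:crt}

\subsection{Embeddings of the CRT}
Let $\ex$ be a normalised Brownian excursion, and put
\[
d_\ex(u,v)=\ex(u)+\ex(v)-2\min_{[u,v]}\ex\qquad(0\le u\le v\le1).
\]
Identifying points at distance zero gives a compact $\R$-tree $(T_\ex,d_\ex)$, the CRT. It carries the image $\mu$ of Lebesgue measure. By \cite{Tro}, it almost surely has no embedding satisfying \eqref{eq:snow}, for any $\alpha$ and $n$. The next theorem shows that this failure is only logarithmic.

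\begin{theorem}\label{thm:crt}
Almost surely, the following hold for all $n\ge1$ and $0<\alpha<1$.
\begin{enumerate}[\upshape(i)]
\item The CRT has an embedding of exponent $\alpha$ into $\R^n$ if and only if $\alpha n\ge2$.
\item If $\alpha n>2$, the embedding can be chosen to be logarithmic.
\item The CRT has an embedding of exponent $1$ into $\R^3$.
\end{enumerate}
\end{theorem}

\subsection{Proofs for Section~\ref{sec:crt}}
Here and in the next section, covering numbers are obtained from the volumes of balls.

\begin{lemma}\label{lem:volume}
Let $X$ be a compact subset of a metric space, and let $\mu$ be a Borel measure on that space with $\mu(X)>0$. Suppose that
\[
r^s/V(r)\le\mu(B(x,r))\le V(r)\,r^s\qquad(x\in X,\ 0<r\le1),
\]
where $V\ge1$ is non-increasing and $V(r)=r^{-o(1)}$. Then $X$ satisfies $(\mathrm C_r)$ for all $r\le1$ with $A$ a constant multiple of $V(r/4)^2$, and $\dimqA X=s$.
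\end{lemma}

\begin{proof}
Let $r\le R\le1/2$ and $\diam E\le R$. Choose a maximal subset of $E$ with mutual distances greater than $r/2$. The balls of radius $r/2$ about its points cover $E$. The balls of radius $r/4$ are disjoint and lie in a ball of radius $2R$ centred in $E$. Hence $N(E,r)\le8^sV(r/4)^2(R/r)^s$. For $R>1/2$, first split $X$ into finitely many sets of diameter at most $1/2$. In the other direction, $N(X,r)\ge\mu(X)\,r^{-s}/V(r)$, so $\dimqA X\ge s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crt}]
Croydon \cite{Cro} proved that almost surely there is $C$ with
\[
C^{-1}r^2/\ell(r)\le\mu(B(x,r))\le Cr^2\ell(r)\qquad(x\in T_\ex,\ 0<r\le1).
\]
So Lemma~\ref{lem:volume} applies with $s=2$ and $V=C\ell$. Every $\R$-tree has Nagata dimension at most $1$ \cite{LS}. If $\alpha<1$ and $\alpha n\ge2$, then $n\ge3$. All three statements now follow from Theorem~\ref{thm:quasi}.
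\end{proof}

\section{The Brownian map}\label{sec:map}

\subsection{Construction}
Given $\ex$, let $Z$ be the continuous centred Gaussian process on $[0,1]$ with $Z(0)=0$ and $\E[(Z(u)-Z(v))^2\mid\ex]=d_\ex(u,v)$. Regard $[0,1]$ as a circle, and for its two arcs $[u,v]$ and $[v,u]$ put
\[
D^o(u,v)=Z(u)+Z(v)-2\max\Big\{\min_{[u,v]}Z,\ \min_{[v,u]}Z\Big\}.
\]
Let $D$ be the largest pseudometric that is bounded by $D^o$ and vanishes wherever $d_\ex$ does. The quotient $(\M,D)$ is the Brownian map. We again write $\mu$ for the image of Lebesgue measure.

\subsection{Embeddings of the Brownian map and of Liouville quantum gravity}

\begin{theorem}\label{thm:map}
Almost surely, the following hold for all $n\ge1$ and $0<\alpha<1$.
\begin{enumerate}[\upshape(i)]
\item The Brownian map has an embedding of exponent $\alpha$ into $\R^n$ if and only if $\alpha n\ge4$.
\item If $\alpha n>4$, the embedding can be chosen to be logarithmic.
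\item The Brownian map has an embedding of exponent $1$ into $\R^5$, and none into $\R^3$.
\end{enumerate}
\end{theorem}

By \cite{Tro}, the logarithmic factors in (ii) cannot be replaced by constants. The density statement in Theorem~\ref{thm:quasi} applies here as well. For example, every homeomorphism from $\M$ onto the round sphere $\mathbb S^2\subset\R^5$, including the one given by Liouville quantum gravity, is a uniform limit of embeddings of exponent $1$.

Now let $\gamma\in(0,2)$, and let $h$ be a whole-plane Gaussian free field with mean zero on the unit circle. Let $D_h$ be the associated $\gamma$-Liouville quantum gravity metric \cite{GM}, and let $d_\gamma$ be its dimension. We write $X_\gamma$ for the closed unit disc with the restriction of $D_h$.

\begin{theorem}\label{thm:lqg}
Almost surely, for all $n\ge5$ and $\alpha>0$, the space $X_\gamma$ has an embedding of exponent $\alpha$ into $\R^n$ if and only if $d_\gamma/n\le\alpha\le1$. If $\gamma>\sqrt{8/3}$, this holds for all $n\ge1$. In particular, for such $\gamma$ the least dimension that admits an embedding of exponent $1$ is five.
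\end{theorem}

\subsection{Proofs for Section~\ref{sec:map}}

\begin{lemma}\label{lem:nagata}
Almost surely, $\dimN\M\le2$.
\end{lemma}

\begin{proof}
There is a universal constant $A$ such that every connected planar graph satisfies $(\mathrm N_r)$ with $k=2$ for all $r$ \cite{BBE,JL}. By \cite{LG13,Mie} and Skorokhod's representation theorem, $\M$ is almost surely a Gromov--Hausdorff limit of rescaled planar graphs. Given $r$, choose a map from $\M$ to one of these graphs that changes distances by at most $r$, and pull back the cover of the graph at scale $2r$. This verifies $(\mathrm N_r)$ for $\M$ with constant $2A+1$.
\end{proof}

\begin{lemma}\label{lem:mapvolume}
Almost surely there is $C$ such that
\[
C^{-1}r^4\ell(r)^{-3}\le\mu(B(x,r))\le Cr^4\ell(r)\qquad(x\in\M,\ 0<r\le1).
\]
\end{lemma}

\begin{proof}
L\'evy's modulus of continuity for $\ex$ gives $d_\ex(u,v)\le C(|u-v|\,\ell(|u-v|))^{1/2}$, with $C$ random. Dudley's chaining bound for the conditionally Gaussian process $Z$ then gives
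\[
|Z(u)-Z(v)|\le C|u-v|^{1/4}\ell(|u-v|)^{3/4}.
\]
The distance $D(u,v)\le D^o(u,v)$ is at most twice the oscillation of $Z$ between $u$ and $v$. So every ball of radius $r$ contains the image of an interval of length $cr^4\ell(r)^{-3}$. This is the lower bound.

For the upper bound we work under the excursion measure $\mathbb N_0$ of the Brownian snake. Under $\mathbb N_0$ the same construction yields a space of total volume $\sigma$, and conditionally on $\sigma$ this space is a rescaled Brownian map. Let $x$ be sampled from $\mu/\sigma$. Le Gall's moment estimates \cite{LG22} give a constant $C$ such that
\[
\mathbb N_0\big[\mu(B(x,r))^p\big]\le C^p\,p!\,r^{4p-2}\qquad(r>0,\ p=1,2,\dots).
\]
Summing over $p$, we get $\mathbb N_0[\exp(c\,\mu(B(x,r))/r^4)-1]\le Cr^{-2}$ for some $c>0$. Hence, for a large constant $b$ and all $r\le1$,
\[
\mathbb N_0\big(\mu(B(x,2r))>b\,r^4\ell(r)\big)\le Cr^6 .
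\]
If some ball $B(y,r)$ has mass greater than $b\,r^4\ell(r)$, then this event occurs for all $x\in B(y,r)$, which is a set of mass at least $r^4$. Therefore
\[
\mathbb N_0\Big(\sigma\le2,\ \sup_y\mu(B(y,r))>b\,r^4\ell(r)\Big)\le2Cr^2 .
\]
The Borel--Cantelli lemma along $r=2^{-j}$ proves the upper bound $\mathbb N_0$-almost everywhere on $\{\sigma\le2\}$. By scaling, it holds almost surely for $\M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:map}]
By Lemmas~\ref{lem:volume} and~\ref{lem:mapvolume}, $\dimqA\M=4$, and $(\mathrm C_r)$ holds with $s=4$ and $A=C\ell(r)^6$. By Lemma~\ref{lem:nagata}, the hypothesis on the Nagata dimension in Theorem~\ref{thm:quasi} holds for every $n\ge5$. If $\alpha<1$ and $\alpha n\ge4$, then $n\ge5$. All three statements follow from that theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lqg}]
Almost surely, $D_h$ is a geodesic metric on the plane that induces the Euclidean topology \cite{GM}. Every such metric has Nagata dimension at most $2$ \cite{JL}, so $\dimN X_\gamma\le2$. Let $\mu_h$ be the Liouville area measure. Ang, Falconet and Sun \cite{AFS} proved that almost surely, for every $\eps>0$, there is $C$ with
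\[
C^{-1}r^{d_\gamma+\eps}\le\mu_h(B(x,r))\le Cr^{d_\gamma-\eps}\qquad(x\in X_\gamma,\ 0<r\le1).
\]
Lemma~\ref{lem:volume} gives $\dimqA X_\gamma=d_\gamma$. By Ding and Gwynne \cite{DG}, $d_\gamma$ is strictly increasing in $\gamma$, equals $4$ at $\gamma=\sqrt{8/3}$, and is at most $2\sqrt6<5$. For $n\ge5$ and $\alpha\le1$ the claim is therefore Theorem~\ref{thm:quasi}. Exponents $\alpha>1$ are excluded because $X_\gamma$ contains a non-trivial geodesic. If $\gamma>\sqrt{8/3}$ and $n\le4$, then $d_\gamma>n$, so no exponent is possible.
\end{proof}

\section{The borderline cases}\label{sec:discussion}

Theorems~\ref{thm:crt} and~\ref{thm:map} decide the existence of an embedding for every exponent and every dimension, with one exception each.

\begin{question}
Does the Brownian map have an embedding of exponent $1$ into $\R^4$? Does the CRT have one into $\R^2$?
\end{question}

Both of our operations reach their limit here. When $n=2k$, two $k$-simplices in general position can meet, so Lemma~\ref{lem:separate} fails. When $\alpha=1$ and $s=n$, there is no exponent strictly between $s/n$ and $1$ with which to apply Lemma~\ref{lem:spread}. A positive answer would have to use that these particular spaces are planar, and not just their dimensions.

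A second problem concerns the size of the error. We reach $\alpha=1$ and $\alpha=4/n$ by varying the exponent slowly, and this loses the logarithmic bounds.

\begin{question}
Does the Brownian map have a logarithmic embedding of exponent $1$ into $\R^5$? Does it have a logarithmic embedding of exponent $4/n$ into $\R^n$ for $n\ge5$?
\end{question}

The lower bound of \cite{MRY} for random triangulations suggests that at exponent $1$ some power of the logarithm is unavoidable, however large the dimension.

\begin{thebibliography}{99}

\bibitem{ABN} I.~Abraham, Y.~Bartal and O.~Neiman, \emph{Embedding metric spaces in their intrinsic dimension}, Proc.\ 19th ACM--SIAM Symposium on Discrete Algorithms (2008), 363--372.

\bibitem{Ald} D.~Aldous, \emph{The continuum random tree III}, Ann.\ Probab.\ \textbf{21} (1993), 248--289.

\bibitem{AS} N.~Alon and J.~H.~Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.

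\bibitem{AFS} M.~Ang, H.~Falconet and X.~Sun, \emph{Volume of metric balls in Liouville quantum gravity}, Electron.\ J.\ Probab.\ \textbf{25} (2020).

\bibitem{Ass} P.~Assouad, \emph{Plongements lipschitziens dans $\R^n$}, Bull.\ Soc.\ Math.\ France \textbf{111} (1983), 429--448.

\bibitem{BBE} M.~Bonamy, N.~Bousquet, L.~Esperet, C.~Groenland, C.-H.~Liu, F.~Pirot and A.~Scott, \emph{Asymptotic dimension of minor-closed families and Assouad--Nagata dimension of surfaces}, J.\ Eur.\ Math.\ Soc.\ \textbf{26} (2024), 3739--3791.

\bibitem{CT} E.-K.~Chrontsios-Garitsis and S.~Troscheit, \emph{Minkowski weak embedding theorem}, preprint, 2024.

\bibitem{Cro} D.~A.~Croydon, \emph{Volume growth and heat kernel estimates for the continuum random tree}, Probab.\ Theory Related Fields \textbf{140} (2008), 207--238.

\bibitem{DS} G.~David and M.~Snipes, \emph{A non-probabilistic proof of the Assouad embedding theorem with bounds on the dimension}, Anal.\ Geom.\ Metr.\ Spaces \textbf{1} (2013), 36--41.

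\bibitem{DG} J.~Ding and E.~Gwynne, \emph{The fractal dimension of Liouville quantum gravity: universality, monotonicity, and bounds}, Comm.\ Math.\ Phys.\ \textbf{374} (2020), 1877--1934.

\bibitem{GG} M.~Gromov and L.~Guth, \emph{Generalizations of the Kolmogorov--Barzdin embedding estimates}, Duke Math.\ J.\ \textbf{161} (2012), 2549--2603.

\bibitem{GKL} A.~Gupta, R.~Krauthgamer and J.~R.~Lee, \emph{Bounded geometries, fractals, and low-distortion embeddings}, Proc.\ 44th IEEE Symposium on Foundations of Computer Science (2003), 534--543.

\bibitem{GM} E.~Gwynne and J.~Miller, \emph{Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$}, Invent.\ Math.\ \textbf{223} (2021), 213--333.

\bibitem{Hug} L.~Hughes, \emph{Liouville quantum gravity metrics are not doubling}, Electron.\ Commun.\ Probab.\ \textbf{29} (2024).

\bibitem{HK} B.~R.~Hunt and V.~Yu.~Kaloshin, \emph{Regularity of embeddings of infinite-dimensional fractal sets into finite-dimensional spaces}, Nonlinearity \textbf{12} (1999), 1263--1275.

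\bibitem{HW} W.~Hurewicz and H.~Wallman, \emph{Dimension Theory}, Princeton University Press, 1941.

\bibitem{JL} M.~J{\o}rgensen and U.~Lang, \emph{Geodesic spaces of low Nagata dimension}, Ann.\ Fenn.\ Math.\ \textbf{47} (2022), 83--88.

\bibitem{KL} R.~Krauthgamer and J.~R.~Lee, \emph{The intrinsic dimensionality of graphs}, Combinatorica \textbf{27} (2007), 551--585.

\bibitem{LS} U.~Lang and T.~Schlichenmaier, \emph{Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions}, Int.\ Math.\ Res.\ Not.\ (2005), no.~58, 3625--3655.

\bibitem{LR} E.~Le Donne and T.~Rajala, \emph{Assouad dimension, Nagata dimension, and uniformly close metric tangents}, Indiana Univ.\ Math.\ J.\ \textbf{64} (2015), 21--54.

\bibitem{LG13} J.-F.~Le Gall, \emph{Uniqueness and universality of the Brownian map}, Ann.\ Probab.\ \textbf{41} (2013), 2880--2960.

\bibitem{LG22} J.-F.~Le Gall, \emph{The volume measure of the Brownian sphere is a Hausdorff measure}, Electron.\ J.\ Probab.\ \textbf{27} (2022); arXiv:2105.05615.

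\bibitem{LX} F.~L\"u and L.-F.~Xi, \emph{Quasi-Assouad dimension of fractals}, J.\ Fractal Geom.\ \textbf{3} (2016), 187--215.

\bibitem{Luu} J.~Luukkainen, \emph{Assouad dimension: antifractal metrization, porous sets, and homogeneous measures}, J.\ Korean Math.\ Soc.\ \textbf{35} (1998), 23--76.

\bibitem{LM} J.~Luukkainen and H.~Movahedi-Lankarani, \emph{Minimal bi-Lipschitz embedding dimension of ultrametric spaces}, Fund.\ Math.\ \textbf{144} (1994), 181--193.

\bibitem{Mat} J.~Matou\v{s}ek, \emph{Using the Borsuk--Ulam Theorem}, Springer, 2003.

\bibitem{Mie} G.~Miermont, \emph{The Brownian map is the scaling limit of uniform random plane quadrangulations}, Acta Math.\ \textbf{210} (2013), 319--401.

\bibitem{MRY} J.~Miller, J.~Ransford and F.~Yip, \emph{On the $\ell^2$ distortion of random triangulations}, arXiv:2609.40138.

\bibitem{MT1} J.~Miller and Y.~Tian, \emph{The conformal dimension of the Brownian sphere is two}, arXiv:2603.24473.

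\bibitem{MT2} J.~Miller and Y.~Tian, \emph{The conformal dimension of the Brownian tree is one}, arXiv:2604.25769.

\bibitem{MT3} J.~Miller and Y.~Tian, \emph{Quasisymmetric rigidity of the Brownian sphere}, arXiv:2606.10973.

\bibitem{NN} A.~Naor and O.~Neiman, \emph{Assouad's theorem with dimension independent of the snowflaking}, Rev.\ Mat.\ Iberoam.\ \textbf{28} (2012), 1123--1142.

\bibitem{OR} E.~J.~Olson and J.~C.~Robinson, \emph{Almost bi-Lipschitz embeddings and almost homogeneous sets}, Trans.\ Amer.\ Math.\ Soc.\ \textbf{362} (2010), 145--168.

\bibitem{OAI} OpenAI, \emph{A doubling Hilbert subset with no finite-dimensional bi-Lipschitz embedding}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Tro} S.~Troscheit, \emph{On quasisymmetric embeddings of the Brownian map and continuum trees}, Probab.\ Theory Related Fields \textbf{179} (2021), 1023--1046; arXiv:1912.07291.

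\bibitem{Xi} L.-F.~Xi, \emph{Quasi-Lipschitz equivalence of fractals}, Israel J.\ Math.\ \textbf{160} (2007), 1--21.

\end{thebibliography}

\end{document}
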